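\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\ot}{\otimes}
\newcommand{\be}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Sy}{\mathfrak{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Vec}{\operatorname{Vec}}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\sEnd}{\underline{\End}}

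\begin{document}

\title[Growth of cohomology of finite tensor categories]
{Growth of cohomology of finite tensor categories and Hilbert series of Nichols algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the cohomology of every finite tensor category in characteristic
zero, and in particular of every finite-dimensional complex Hopf algebra, grows
at most like $n^{c\log n}$. The finite generation conjecture of Etingof and
Ostrik predicts polynomial growth, while the general bound previously available
was exponential. We deduce that the Hilbert series of every finite-dimensional
Nichols algebra in the representation category of a twisted quantum double
$D^\omega(G)$ is a product of cyclotomic polynomials. We also show that, in any
characteristic, the Yoneda algebra of every object of a finite tensor category
satisfies a polynomial identity.
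\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\C$ be a finite tensor category, for instance the representation category
of a finite-dimensional Hopf algebra. In \cite[Conj.~2.18]{EO} Etingof and
Ostrik conjectured that the algebra $\Ext^*_\C(\be,\be)$ is finitely generated
and that each $\Ext^*_\C(\be,X)$ is a finitely generated module over it. This
is known for finite groups \cite{Ev}, finite group schemes and supergroup
schemes \cite{FS,Dr}, Drinfeld doubles of finite group schemes \cite{Ne}, small
quantum groups \cite{GK}, large families of pointed Hopf algebras
\cite{MPSW,AAPW,SV}, and some categories Morita equivalent to these \cite{NP}.
The proofs depend on the particular structure of these examples.

The conjecture implies that $\dim\Ext^n_\C(X,Y)$ is bounded by a polynomial in
$n$. This is what makes the complexity of an object finite and allows one to
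compare it with the dimension of its support variety \cite{BPW}. For a general
$\C$, and even for a general complex Hopf algebra, the only earlier bound known
to us is the exponential one. That bound holds for all finite-dimensional
algebras, and many self-injective algebras attain it. In this paper we show that
in characteristic zero the growth is always at most quasi-polynomial.

Our starting point is the work of Naidu, Nikshych, and Witherspoon \cite{NNW}.
For a finite group $G$ with a $3$-cocycle $\omega$, they determined the fusion
subcategories of the center $\Z(\Vec_G^\omega)\cong\Rep(D^\omega(G))$ by finding
which objects centralize each other. In particular, they found the symmetric
subcategories. An object $X$ lies in a symmetric subcategory exactly when the
pure braid groups act trivially on its tensor powers. We consider an
\emph{arbitrary} object $X$ of the center of $\C$, and count the composition
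factors of the braid group action on $X^{\ot n}$ on which the pure braid group
acts trivially. There turn out to be very few of them. On the other hand, for a
suitable $X$ they account for all of the cohomology of the center.

The result has a consequence for $\Rep(D^\omega(G))$ itself. This category
contains the Nichols algebras from which pointed Hopf algebras are built
\cite{AS}. The Hilbert series of all known finite-dimensional Nichols algebras
are products of cyclotomic polynomials. For diagonal braidings this follows from
the existence of a PBW basis. For nonabelian $G$ it has been an unexplained
feature of the examples \cite{GHV,LL}, and Lentner and Lochmann \cite{LL} found
that it persists for graded traces of group elements. We prove that it always
holds.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Main results}

We work over an algebraically closed field $k$. Its characteristic is zero,
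except in Theorem~\ref{thm3} and Sections~\ref{prelim: ftc}, \ref{prelim: stable},
and \ref{sec: PI}, where it is arbitrary. We write $\ell(X)$ for the length of an
object $X$ and $\FPdim$ for Frobenius--Perron dimension. Logarithms are to base~$2$.

\begin{theorem}
\label{thm1}
Let $\C$ be a finite tensor category over a field of characteristic zero, and let
$c=1000\,\FPdim(\C)^{12}$. Then for all objects $X,Y$ of $\C$ and all $n\geq 2$,
\[
\dim \Ext^n_\C(X,Y)\;\leq\; \ell(X)\,\ell(Y)\; n^{c\log n}.
\]
\end{theorem}

The theorem applies to modules over any finite-dimensional Hopf or quasi-Hopf
algebra $H$, in which case $\FPdim(\C)=\dim H$. It does not settle the conjecture
of Etingof and Ostrik: we do not prove finite generation, and our exponent has a
factor $\log n$ that the conjecture says is unnecessary. The bound is, however,
strong enough to yield the next result.

\begin{theorem}
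\label{thm2}
Let $R=\bigoplus_{i\geq 0} R_i$ be a finite-dimensional graded Hopf algebra in
$\Rep(D^\omega(G))$ with $R_0=\be$, for example a finite-dimensional Nichols algebra.
\begin{enumerate}
\item[(i)] The Hilbert series $\sum_i (\dim R_i)\,t^i$ is a product of cyclotomic
polynomials.
\item[(ii)] If $\omega=1$, then for each $g\in G$ all roots of the graded trace
$\sum_i \Tr(g|_{R_i})\,t^i$ are roots of unity.
\end{enumerate}
\end{theorem}

We prove a version of this for every braided fusion category.

The finite generation conjecture also predicts that $\Ext^*_\C(X,X)$ is a finite
module over a commutative subalgebra, and hence satisfies a polynomial identity.
We prove the latter property unconditionally.

\begin{theorem}
\label{thm3}
Let $\C$ be a finite tensor category over a field of any characteristic.
\begin{enumerate}
\item[(i)] For each object $X$, the algebra $\Ext^*_\C(X,X)$ satisfies a polynomial
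identity.
\item[(ii)] Let $S$ be the direct sum of the simple objects of $\C$. If the algebra
$\Ext^*_\C(S,S)$ is finitely generated, then $\dim\Ext^n_\C(X,Y)$ is bounded by a
polynomial in $n$ for all $X$ and $Y$.
\end{enumerate}
\end{theorem}

Several of our tools come from earlier work. Deligne \cite{D} used the
exponential growth of tensor powers in a symmetric category to force the
vanishing of Schur functors, and Proposition~\ref{hook} adapts his argument.
Lemma~\ref{length lemma} rests on the hook theorem of Berele and Regev \cite{BR}.
The counting argument behind Theorem~\ref{thm3} is modeled on that of Regev
\cite{Re}. The center was used to study finite generation by Negron and Plavnik
\cite{NP}. The new steps are the doubling inequality \eqref{doubling} for braid
group representations and its application to cohomology.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
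\subsection{Organization of the paper}

In Section 2 we collect the facts that we use about finite tensor categories,
their stable categories, and symmetric groups.

In Section 3 we define the symmetric part of a tensor power in a braided finite
tensor category and bound its length.

In Section 4 we bound the cohomology, first for braided categories and then in
general. Theorem~\ref{thm1} is proved there as Theorem~\ref{general growth}.

Section 5 concerns Hilbert series and Section 6 polynomial identities.
Theorem~\ref{thm2} is Corollary~\ref{Nichols}, and Theorem~\ref{thm3} combines
Theorem~\ref{PI theorem} with Corollary~\ref{PI corollary}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

\subsection{Finite tensor categories}
\label{prelim: ftc}

A \emph{finite tensor category} is a rigid monoidal $k$-linear abelian category
with simple unit object $\be$ that is equivalent, as an abelian category, to the
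category of finite-dimensional modules over a finite-dimensional algebra. We
suppress associativity and unit constraints.

Let $\C$ be such a category, with simple objects $X_1,\dots,X_s$ and projective
covers $P_1,\dots,P_s$. By definition,
$\FPdim(\C)=\sum_i\FPdim(X_i)\FPdim(P_i)$. We use the following facts, for which
see \cite{EO} and \cite[Chs.~4, 6, 7]{EGNO}.

\begin{enumerate}
\item[(a)] The tensor product is exact in each variable. The tensor product of a
projective object with any object, on either side, is projective. An object is
projective if and only if it is injective.
\item[(b)] The function $\FPdim$ is additive on short exact sequences,
multiplicative on tensor products, invariant under duality, and at least $1$ on
simple objects. In particular, $\ell(X)\leq\FPdim(X)$.
\item[(c)] The center $\Z(\C)$ is a braided finite tensor category, and
$\FPdim(\Z(\C))=\FPdim(\C)^2$. The forgetful functor $F:\Z(\C)\to\C$ is an exact
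tensor functor. It preserves Frobenius--Perron dimensions and takes projective
objects to projective objects.
\end{enumerate}

Put
\[
S:=\bigoplus_i X_i,\qquad P:=\bigoplus_i P_i .
\]
Both objects have Frobenius--Perron dimension at most $\FPdim(\C)$. The functor
$\Hom(P,-)$ is exact and $\dim\Hom(P,X)=\ell(X)$. Any projective object $Q$ is a
direct summand of $P^{\oplus\ell(Q)}$. By (a), $P$ is also the direct sum of the
injective hulls of the $X_i$.

\subsection{The stable category}
\label{prelim: stable}

Call a morphism in $\C$ \emph{null} if it factors through a projective object.
By (a), null morphisms are preserved by tensoring with arbitrary morphisms.
Let $\sHom(X,Y)$ be the quotient of $\Hom(X,Y)$ by the null morphisms. These
quotients are the Hom-spaces of the \emph{stable category} of $\C$.

Let $I$ be the injective hull of $\be$, and define an object $W$ by the exact sequence
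\begin{equation}
\label{W}
0\to\be\to I\to W\to 0.
\end{equation}
Note that $\ell(W)\leq\FPdim(\C)$.

\begin{lemma}
\label{stable lemma}
\begin{enumerate}
\item[(i)] For $n\geq 1$ and any object $Y$ we have
$\Ext^n_\C(Y,\be)\cong\sHom(Y,W^{\ot n})$.
\item[(ii)] The space $\sEnd(W\ot W)$ is spanned by the identity morphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Tensoring \eqref{W} with an object $X$ gives an exact sequence
\[
0\to X\to I\ot X\to W\ot X\to 0
\]
whose middle term is projective and injective. The sequences for $X=W^{\ot j}$,
$j\geq 0$, splice to an injective resolution of $\be$. Hence $\Ext^n_\C(Y,\be)$ is
the cokernel of
\[
\Hom(Y,I\ot W^{\ot(n-1)})\to\Hom(Y,W^{\ot n}).
\]
The image of this map consists precisely of the null morphisms, which proves (i).

The same sequences show that $W\ot-$ is the suspension functor of the stable
category. This functor is an autoequivalence \cite[Sect.~I.2]{Ha}. Therefore
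$\sEnd(W\ot W)\cong\sEnd(\be)$ as algebras, which proves (ii).
\end{proof}

\subsection{Braid groups and symmetric groups}

Let $B_n$ be the braid group on $n$ strands, with generators
$\sigma_1,\dots,\sigma_{n-1}$. The \emph{pure braid group} $PB_n$ is the kernel of
the projection onto the symmetric group $\Sy_n$. If $X$ is an object of a braided
category with braiding $c$, then $B_n$ acts on $X^{\ot n}$, with $\sigma_i$ acting
by $c_{X,X}$ on the factors $i$ and $i+1$.

We regard representations of $\Sy_n$ as $B_n$-modules. They are semisimple, since
$k$ has characteristic zero. We write $M\leq M'$ if $M$ is isomorphic to a
subrepresentation of $M'$. The irreducible representation labeled by a partition
$\lambda$ of $n$ is denoted by $[\lambda]$. For a vector space $U$, the group
$\Sy_n$ acts on $U^{\ot n}$ by permuting the factors.

\begin{lemma}
\label{length lemma}
Let $\lambda$ be a partition of $n$ with $\lambda_{r+1}\leq r$, and let $U$ be a
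vector space of dimension $m$. The representation $[\lambda]\ot U^{\ot n}$ of $\Sy_n$
has length at most $(n+1)^{4r^2m^2}$.
\end{lemma}

\begin{proof}
Let $k^{r|r}$ be the super vector space whose even and odd parts have dimension $r$.
The hook theorem \cite{BR} states that $[\lambda]$ occurs in the signed permutation
representation $(k^{r|r})^{\ot n}$ if and only if $\lambda_{r+1}\leq r$. Thus
$[\lambda]\ot U^{\ot n}\leq E^{\ot n}$, where $E=k^{r|r}\ot U$ has total dimension $2rm$.

The length of $E^{\ot n}$ is at most $\dim\End_{\Sy_n}(E^{\ot n})$. The space
$\End_k(E^{\ot n})$ has a basis indexed by the words of length $n$ in an alphabet of
$(2rm)^2$ letters, and $\Sy_n$ permutes this basis up to sign. So the dimension of
its invariant subspace is at most the number of orbits of words. An orbit is
determined by the number of occurrences of each letter, and therefore there are at
most $(n+1)^{(2rm)^2}$ orbits.
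\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The symmetric part of tensor powers in a braided category}
\label{sec: symmetric part}

Throughout this section $\B$ is a braided finite tensor category, $S$ and $P$ are its
objects defined in Section~\ref{prelim: ftc}, and
\[
D:=\FPdim(\B).
\]

\subsection{The symmetric part of a braid group representation}

\begin{definition}
Let $M$ be a finite-dimensional $B_n$-module. Its \emph{symmetric part} $M^{\sym}$ is
the direct sum, with multiplicities, of those composition factors of $M$ on which
$PB_n$ acts trivially. It is a representation of $\Sy_n$, defined up to isomorphism.
\end{definition}

\begin{lemma}
\label{sym lemma}
Let $M$ be a finite-dimensional $B_n$-module.
\begin{enumerate}
\item[(i)] If $M'\subseteq M$ is a submodule, then
$M^{\sym}\cong (M')^{\sym}\oplus(M/M')^{\sym}$.
\item[(ii)] If $N$ is a representation of $\Sy_n$, then
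$(M\ot N)^{\sym}\cong M^{\sym}\ot N$.
\item[(iii)] Let $\varphi:B_m\to B_n$ be a homomorphism with
$\varphi(PB_m)\subseteq PB_n$. Then $\varphi^*(M^{\sym})\leq(\varphi^*M)^{\sym}$.
In particular, the length of $M^{\sym}$ is at most that of $(\varphi^*M)^{\sym}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the Jordan--H\"older theorem. By (i), we may assume in (ii) and (iii)
that $M$ is simple.

Suppose that $PB_n$ acts trivially on $M$. Then $M\ot N$ and $\varphi^*M$ are
representations of $\Sy_n$ and $\Sy_m$. They are semisimple, so they coincide with
their symmetric parts, and both claims hold.

Suppose that $PB_n$ acts nontrivially on $M$. Then $M^{\sym}=0$, so (iii) is clear. The
subspace of $PB_n$-invariants is a proper submodule of $M$, hence zero. By Clifford's
theorem $M$ is semisimple over the normal subgroup $PB_n$, so it has no trivial
composition factor over $PB_n$. As a $PB_n$-module, $M\ot N$ is a direct sum of copies
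of $M$. Hence $(M\ot N)^{\sym}=0$.
\end{proof}

\begin{definition}
For an object $X$ of $\B$ and $n\geq 1$, let
\[
T_n(X):=\Hom(P,X^{\ot n})^{\sym},
\]
and let $t_n(X)$ be the length of the $\Sy_n$-representation $T_n(X)$.
\end{definition}

\begin{remark}
If $X$ centralizes itself, as happens for the objects of the symmetric subcategories
described in \cite{NNW}, then $T_n(X)$ is all of $\Hom(P,X^{\ot n})$. If $\B$ is a
complex fusion category, then the braid group representations are semisimple by a
theorem of Godfard \cite{Go}, and $T_n(X)$ is the space of pure braid invariants.
For non-semisimple $\B$ the representations need not be semisimple. We count
composition factors because this count is additive in exact sequences.
\end{remark}

\begin{lemma}
\label{reduction to S}
Let $X$ be an object of $\B$, and let $U$ be a vector space of dimension $\ell(X)$. Then
$T_n(X)\leq T_n(S)\ot U^{\ot n}$.
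\end{lemma}

\begin{proof}
Choose a composition series $0=X^0\subset X^1\subset\cdots\subset X^{\ell(X)}=X$, and
let $\gr X$ be the direct sum of its factors. Filter $X^{\ot n}$ by the subobjects
\[
F_a=\sum_{a_1+\cdots+a_n\leq a}X^{a_1}\ot\cdots\ot X^{a_n}.
\]
Since the tensor product is exact in each variable, the associated graded object is
$(\gr X)^{\ot n}$. By naturality of the braiding, each $F_a$ is stable under $B_n$, and
the induced action on $(\gr X)^{\ot n}$ is the one given by the braiding of $\gr X$.
Exactness of $\Hom(P,-)$ and Lemma~\ref{sym lemma}(i) now give $T_n(X)\cong T_n(\gr X)$.

The object $\gr X$ is a direct summand of $S^{\oplus\ell(X)}=S\ot U$. Hence
$\Hom(P,(\gr X)^{\ot n})$ is a direct summand of the $B_n$-module
\[
\Hom(P,(S\ot U)^{\ot n})\cong\Hom(P,S^{\ot n})\ot U^{\ot n},
\]
where $B_n$ acts on $U^{\ot n}$ through $\Sy_n$. The claim follows from
Lemma~\ref{sym lemma}(ii).
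\end{proof}

\subsection{The partitions that occur}

For $m\leq n$ we embed $B_m$ in $B_n$ as the braid group of the first $m$ strands.

\begin{lemma}
\label{restriction}
The restriction of $\Hom(P,S^{\ot n})$ to $B_m$ is a direct summand of a direct sum of
copies of $\Hom(P,S^{\ot m})$. If $n=m+1$, then at most $D^2$ copies are needed, and so
\begin{equation}
\label{one step}
t_{m+1}(S)\leq D^2\,t_m(S).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=S^{\ot(n-m)}$. For the appropriate dual $Y^\vee$ of $Y$ there is an isomorphism
$\Hom(P,A\ot Y)\cong\Hom(P\ot Y^\vee,A)$ that is natural in $A$. For $A=S^{\ot m}$ it
is therefore $B_m$-equivariant. The object $P\ot Y^\vee$ is projective, so it is a direct
summand of $\ell(P\ot Y^\vee)$ copies of $P$. When $n=m+1$, this number is at most
$\FPdim(P)\FPdim(S)\leq D^2$. The inequality \eqref{one step} now follows from
Lemma~\ref{sym lemma}(iii).
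\end{proof}

\begin{proposition}
\label{hook}
Let $r=\lceil 6D\rceil$. If $[\lambda]$ occurs in $T_n(S)$ for some $n$, then
$\lambda_{r+1}\leq r$.
\end{proposition}

\begin{proof}
Let $q=r+1$ and $m=q^2$, and let $\mu$ be the partition of $m$ whose diagram is a
$q\times q$ square. Suppose that $\lambda_{r+1}>r$. Then $\lambda$ contains $\mu$, so by
the branching rule $[\mu]$ occurs in the restriction of $[\lambda]$ to $\Sy_m$. Thus
$[\mu]$ is a composition factor of the restriction of $\Hom(P,S^{\ot n})$ to $B_m$. By
Lemma~\ref{restriction} it is a composition factor of $\Hom(P,S^{\ot m})$. Therefore
\[
\dim[\mu]\leq\ell(S^{\ot m})\leq D^m .
\]
On the other hand, all hook lengths of $\mu$ are less than $2q$. The hook length formula
and the inequality $m!\geq(m/e)^m$ give
\[
\dim[\mu]\geq\frac{m!}{(2q)^m}\geq\Big(\frac{q}{2e}\Big)^m>D^m,
\]
because $q>6D>2eD$. This is a contradiction.
\end{proof}

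\begin{corollary}
\label{polynomial comparison}
For every object $X$ of $\B$ and every $n\geq 1$,
\[
t_n(X)\leq(n+1)^{196\,D^2\,\ell(X)^2}\;t_n(S).
\]
\end{corollary}

\begin{proof}
By Proposition~\ref{hook}, $T_n(S)$ is a direct sum of $t_n(S)$ representations
$[\lambda]$ with $\lambda_{r+1}\leq r$. Apply Lemma~\ref{reduction to S}, and then apply
Lemma~\ref{length lemma} to each summand. Since $D\geq 1$ we have $r\leq 7D$, so
$4r^2\leq 196D^2$.
\end{proof}

\subsection{The doubling inequality}

Corollary~\ref{polynomial comparison} says that replacing $S$ by a larger object costs
only a polynomial factor. Grouping the strands in pairs replaces $S$ by $S\ot S$, but it
also halves the number of strands. Iterating this gives the main result of the section.

\begin{theorem}
\label{braid theorem}
For all $n\geq 2$ we have $t_n(S)\leq n^{200\,D^6\log n}$.
\end{theorem}

\begin{proof}
Let $\varphi:B_m\to B_{2m}$ be the homomorphism that replaces each strand by two parallel
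strands. It takes pure braids to pure braids. By the hexagon axioms, the action of $B_m$
on $S^{\ot 2m}$ through $\varphi$ is its action on $(S\ot S)^{\ot m}$ by the braiding of
$S\ot S$. Hence $t_{2m}(S)\leq t_m(S\ot S)$ by Lemma~\ref{sym lemma}(iii). Since
$\ell(S\ot S)\leq D^2$, Corollary~\ref{polynomial comparison} yields
\begin{equation}
\label{doubling}
t_{2m}(S)\leq(m+1)^{a}\,t_m(S),\qquad\text{where } a=196\,D^6 .
\end{equation}

Let $n\geq 2$ and $m=\lfloor n/2\rfloor$, so that $m+1\leq n$. We apply \eqref{one step}
if $n$ is odd, and then \eqref{doubling}. In either case we obtain
\[
t_n(S)\leq D^2\,n^{a}\;t_{\lfloor n/2\rfloor}(S).
\]
After $\lfloor\log n\rfloor$ such steps we reach $t_1(S)=\ell(S)\leq D$. Therefore
\[
t_n(S)\leq D\,(D^2n^a)^{\log n}\leq n^{3\log D+a\log n}\leq n^{200\,D^6\log n},
\]
where we used $\log n\geq 1$ and $\log D\leq D^6$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
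\section{Growth of cohomology}

\subsection{Braided finite tensor categories}

We keep the notation of Section~\ref{sec: symmetric part}. Let $W$ be the object of $\B$
defined by \eqref{W}. The next lemma says that $W$ centralizes itself in the stable
category, although it need not do so in $\B$.

\begin{lemma}
\label{stable braiding}
There is a sign $\kappa\in\{1,-1\}$ such that $c_{W,W}-\kappa\,\id_{W\ot W}$ is null.
\end{lemma}

\begin{proof}
For an object $A$ of $\B$, let
\[
u_A:=c_{W,A}\circ c_{A,W}-\id_{A\ot W}.
\]
This endomorphism of $A\ot W$ is natural in $A$, and $u_\be=0$. Consider the exact sequence
\[
0\to\be\ot W\to I\ot W\xrightarrow{\;p\;}W\ot W\to 0 .
\]
By naturality, $u_I$ vanishes on $\be\ot W$. So $u_I=v\circ p$ for some morphism
$v:W\ot W\to I\ot W$. By naturality again,
\[
u_W\circ p=p\circ u_I=p\circ v\circ p .
\]
Since $p$ is an epimorphism, $u_W=p\circ v$. Thus $u_W=c_{W,W}^2-\id$ factors through the
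projective object $I\ot W$, so it is null.

By Lemma~\ref{stable lemma}(ii), $c_{W,W}-\kappa\,\id$ is null for some $\kappa\in k$.
Then $(\kappa^2-1)\,\id$ is null. Either $\kappa=\pm1$, or every endomorphism of $W\ot W$
is null and we may take $\kappa=1$.
\end{proof}

\begin{proposition}
\label{braided growth}
For every simple object $Y$ of $\B$ and every $n\geq 2$,
\[
\dim\Ext^n_\B(Y,\be)\leq t_n(W)\leq n^{600\,D^6\log n}.
\]
\end{proposition}

\begin{proof}
There is an epimorphism $P\to Y$, so $\Hom(Y,W^{\ot n})$ is a $B_n$-submodule of
$\Hom(P,W^{\ot n})$. The null morphisms form a submodule of $\Hom(Y,W^{\ot n})$. Hence
$\sHom(Y,W^{\ot n})$ is a subquotient of the $B_n$-module $\Hom(P,W^{\ot n})$.

By Lemma~\ref{stable braiding}, each endomorphism $\sigma_i-\kappa\,\id$ of $W^{\ot n}$ is
null. So each $\sigma_i$ acts on $\sHom(Y,W^{\ot n})$ by the scalar $\kappa$. This space is
therefore a direct sum of copies of the trivial representation of $\Sy_n$, or of copies of
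the sign representation. In either case it is its own symmetric part, and its length equals
its dimension. By Lemma~\ref{sym lemma}(i) this dimension is at most $t_n(W)$. The first
inequality now follows from Lemma~\ref{stable lemma}(i).

Since $\ell(W)\leq D$ and $n+1\leq n^2$, Corollary~\ref{polynomial comparison} gives
$t_n(W)\leq n^{392\,D^4}\,t_n(S)$. The second inequality follows from
Theorem~\ref{braid theorem}.
\end{proof}

\subsection{Arbitrary finite tensor categories}

\begin{theorem}
\label{general growth}
Let $\C$ be a finite tensor category and let $c=1000\,\FPdim(\C)^{12}$. For all objects
$X,Y$ of $\C$ and all $n\geq 2$,
\[
\dim\Ext^n_\C(X,Y)\leq\ell(X)\,\ell(Y)\,n^{c\log n}.
\]
\end{theorem}

\begin{proof}
By the long exact sequences of $\Ext$, we may assume that $X$ and $Y$ are simple. Let
$\B=\Z(\C)$, so that $D=\FPdim(\C)^2$, and let $J^\bullet$ be a minimal injective
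resolution of $\be$ in $\B$. The injective hull of a simple object $A$ of $\B$ occurs in
$J^n$ with multiplicity $\dim\Ext^n_\B(A,\be)$. The direct sum of all these injective hulls
has Frobenius--Perron dimension at most $D$. By Proposition~\ref{braided growth},
\[
\FPdim(J^n)\leq D\,n^{600\,D^6\log n}.
\]

By facts (a) and (c) of Section~\ref{prelim: ftc}, the complex $F(J^\bullet)\ot Y$ is an
injective resolution of $Y$ in $\C$. Since $X$ is simple and $\FPdim(Y)\leq D$, we get
\[
\dim\Ext^n_\C(X,Y)\leq\ell\big(F(J^n)\ot Y\big)\leq\FPdim(J^n)\FPdim(Y)
\leq D^2\,n^{600\,D^6\log n}.
\]
Finally, $D^2\leq n^{2\log D}$ and $D^6=\FPdim(\C)^{12}$.
\end{proof}

\begin{corollary}
For all objects $X,Y$ of $\C$, the Poincar\'e series $\sum_n\dim\Ext^n_\C(X,Y)\,t^n$
converges in the open unit disc. If it is a rational function, then its coefficients grow
at most polynomially.
\end{corollary}

\begin{proof}
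The first claim holds because $(n^{c\log n})^{1/n}\to 1$. The second follows from the
partial fraction decomposition of a rational function with no poles in the open unit disc.
\end{proof}

\begin{remark}
\begin{enumerate}
\item[(i)] The Hochschild cohomology of a finite-dimensional Hopf algebra $H$ is
isomorphic to $\Ext^*_H(k,H^{\mathrm{ad}})$, where $H^{\mathrm{ad}}$ is the adjoint module
\cite{GK}. So it obeys the same bound.
\item[(ii)] The factor $\log n$ in the exponent is the number of times that we apply
\eqref{doubling}. Each application costs a fixed power of $n$, and we do not know how to
avoid this loss.
\item[(iii)] Characteristic zero enters through the representation theory of $\Sy_n$,
most seriously in Lemma~\ref{length lemma}. We do not know whether
Theorem~\ref{general growth} holds in positive characteristic.
\end{enumerate}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
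\section{Hilbert series of Hopf algebras in braided fusion categories}

\subsection{The general case}

Let $\B$ be a braided fusion category with Grothendieck ring $K_0(\B)$. For a graded object
$M=\bigoplus_{i\geq0}M_i$ of $\B$, put
\[
h_M(t):=\sum_i[M_i]\,t^i\in K_0(\B)[t].
\]
Only finitely many $M_i$ are nonzero, since $M$ is an object of $\B$.

Let $R$ be a graded Hopf algebra in $\B$ with $R_0=\be$, and let $R_+=\bigoplus_{i>0}R_i$.
The left $R$-modules in $\B$ form a finite tensor category ${}_R\B$. Its tensor product is
defined using the comultiplication and the braiding, and its duals using the antipode,
which is invertible \cite{Mj,T}. Every object $Y$ of $\B$ is an $R$-module on which $R_+$
acts by zero. The free module $R\ot Y$ is projective, because $\B$ is semisimple.

\begin{theorem}
\label{cyclotomic}
For every ring homomorphism $\chi:K_0(\B)\to k$, all roots of the polynomial
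$\chi(h_R(t))=\sum_i\chi([R_i])\,t^i$ are roots of unity.
\end{theorem}

\begin{proof}
For an object $Y$ of $\B$, the number $\chi([Y])$ is an eigenvalue of the nonnegative
integer matrix of multiplication by $[Y]$. So the values of $\chi$ are algebraic integers,
and we may regard $\chi$ as complex valued. Then $|\chi([Y])|\leq\FPdim(Y)$.

We first show that $\chi(h_R(t))$ has no root in the open unit disc. Construct a minimal
graded free resolution of $\be$ as follows. Put $K_0=\be$. Given the graded module $K_j$,
let $Y_j=K_j/R_+K_j$, and choose a graded splitting $Y_j\to K_j$ in $\B$. The resulting map
$R\ot Y_j\to K_j$ is surjective, by the graded version of Nakayama's lemma. Let $K_{j+1}$
be its kernel. Then $K_{j+1}\subseteq R_+\ot Y_j$, so by induction $Y_j$ is concentrated in
degrees at least $j$. Taking Euler characteristics in each degree, we obtain
\begin{equation}
\label{Euler}
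h_R(t)\,\sum_{j\geq0}(-1)^j\,h_{Y_j}(t)=1\qquad\text{in }K_0(\B)[[t]].
\end{equation}

For a simple object $Y$ of $\B$, the complex $\Hom_R(R\ot Y_\bullet,Y)$ has zero
differentials. Hence $\Ext^j_{{}_R\B}(\be,Y)\cong\Hom_\B(Y_j,Y)$. By
Theorem~\ref{general growth}, there are constants $b$ and $c$ such that
\[
\FPdim(Y_j)=\sum_{Y\text{ simple}}\dim\Hom_\B(Y_j,Y)\,\FPdim(Y)\leq b\,j^{c\log j}
\qquad\text{for all }j\geq 2 .
\]
For $|t|<1$, the sum of the absolute values of the terms of $\chi(h_{Y_j}(t))$ is at most
$\FPdim(Y_j)\,|t|^j$. So the image under $\chi$ of the series in \eqref{Euler} converges
absolutely for $|t|<1$. Therefore $\chi(h_R(t))\neq0$ for $|t|<1$.

This argument applies to every Galois conjugate of $\chi$. Let $f(t)$ be the product of the
polynomials $\chi'(h_R(t))$ over the finitely many Galois conjugates $\chi'$ of $\chi$.
Then $f(t)\in\mathbb{Z}[t]$, $f(0)=1$, and $f$ has no root in the open unit disc. The
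reciprocals of the roots of $f$ are thus nonzero algebraic integers, all of whose
conjugates have absolute value at most $1$. By Kronecker's theorem they are roots of unity.
\end{proof}

\subsection{Twisted quantum doubles}

Let $G$ be a finite group and $\omega$ a $3$-cocycle on $G$. The category
$\Rep(D^\omega(G))$ is a braided fusion category. For $\omega=1$ it is the category of
finite-dimensional Yetter--Drinfeld modules over $G$. The Nichols algebra of an object $V$
is a graded Hopf algebra whose components of degree $0$ and $1$ are $\be$ and $V$ \cite{AS}.

\begin{corollary}
\label{Nichols}
Let $R$ be a finite-dimensional graded Hopf algebra in $\Rep(D^\omega(G))$ with $R_0=\be$.
Then $\sum_i(\dim R_i)\,t^i$ is a product of cyclotomic polynomials. If $\omega=1$ and
$g\in G$, then all roots of $\sum_i\Tr(g|_{R_i})\,t^i$ are roots of unity.
\end{corollary}

\begin{proof}
The assignment $X\mapsto\dim X$ defines a homomorphism of the Grothendieck ring, and so
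does $X\mapsto\Tr(g|_X)$ when $\omega=1$. Apply Theorem~\ref{cyclotomic}. An integer
polynomial with positive leading coefficient and constant term $1$, all of whose roots are
roots of unity, is a product of cyclotomic polynomials.
\end{proof}

\begin{remark}
\begin{enumerate}
\item[(i)] Since $\Rep(D^\omega(G))$ is modular, the homomorphisms from its Grothendieck
ring to $k$ are given by the normalized columns of its $S$-matrix. Theorem~\ref{cyclotomic}
thus imposes one condition on $R$ for each simple object $(a,\chi)$, in the notation of
\cite{NNW}.
\item[(ii)] Let $H=\bigoplus_i H_i$ be any finite-dimensional graded Hopf algebra with $H_0$
semisimple. By Radford's theorem \cite{Ra}, $H$ is the bosonization of a graded Hopf algebra
$R$ with $R_0=\be$ in the braided fusion category of Yetter--Drinfeld modules over $H_0$.
Hence the Hilbert series of $H$ is $\dim H_0$ times a product of cyclotomic polynomials.
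This applies to the graded Hopf algebra associated to the coradical filtration of any
finite-dimensional pointed Hopf algebra.
\end{enumerate}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Polynomial identities of Yoneda algebras}
\label{sec: PI}

In this section the characteristic of $k$ is arbitrary.

Let $\C$ be a finite tensor category and let $Q$ be a projective resolution of $\be$. Then
$Q\ot Q$ is also a projective resolution of $\be$. This gives an associative product
\[
\Ext^i(\be,X)\times\Ext^j(\be,Y)\to\Ext^{i+j}(\be,X\ot Y),\qquad(a,b)\mapsto a\times b .
\]
If $A$ is an algebra in $\C$ with multiplication $\mu$, then $\Ext^*(\be,A)$ is a graded
algebra with product $ab=\mu_*(a\times b)$.

Suppose that $\C$ is braided. The braiding, taken with the Koszul sign, is a chain
automorphism of $Q\ot Q$ that lifts $\id_\be$. It is therefore homotopic to the identity.
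By naturality of the braiding we obtain the formula
\begin{equation}
\label{commutation}
(c_{X,Y})_*(a\times b)=(-1)^{ij}\;b\times a
\end{equation}
(compare \cite[Sect.~3]{MPSW}).

\begin{proposition}
\label{PI braided}
Let $A$ be an algebra in a braided finite tensor category $\B$. Then $\Ext^*_\B(\be,A)$
satisfies a nonzero multilinear polynomial identity.
\end{proposition}

\begin{proof}
Let $d=\FPdim(A)$, and choose $n$ with $n!>2^nd^{\,n+1}$. Let $\mu_n:A^{\ot n}\to A$ be the
iterated multiplication. By \eqref{commutation}, for each $\pi\in\Sy_n$ we can choose a
braid $\beta_\pi\in B_n$ with the following property. For all homogeneous
$a_1,\dots,a_n\in\Ext^*_\B(\be,A)$,
\begin{equation}
\label{permuted product}
a_{\pi(1)}\cdots a_{\pi(n)}
=\varepsilon(\pi,J)\;(\mu_n\circ\beta_\pi)_*(a_1\times\cdots\times a_n),
\end{equation}
where the sign $\varepsilon(\pi,J)$ depends only on $\pi$ and on the set $J$ of indices $i$
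for which $a_i$ has odd degree.

Consider the following conditions on scalars $\alpha_\pi$, $\pi\in\Sy_n$:
\[
\sum_{\pi\in\Sy_n}\alpha_\pi\,\varepsilon(\pi,J)\;\mu_n\circ\beta_\pi=0
\qquad\text{for all }J\subseteq\{1,\dots,n\}.
\]
We have $\dim\Hom(A^{\ot n},A)\leq\ell(A^{\ot n})\,\ell(A)\leq d^{\,n+1}$. So these
conditions amount to at most $2^nd^{\,n+1}$ homogeneous linear equations in $n!$ unknowns,
and they have a nonzero solution. By \eqref{permuted product}, the identity
$\sum_\pi\alpha_\pi\,a_{\pi(1)}\cdots a_{\pi(n)}=0$ then holds for all homogeneous elements.
By multilinearity it holds for all elements.
\end{proof}

\begin{theorem}
\label{PI theorem}
For every object $X$ of a finite tensor category $\C$, the Yoneda algebra $\Ext^*_\C(X,X)$
satisfies a polynomial identity.
\end{theorem}

\begin{proof}
The object $E=X\ot X^*$ is an algebra in $\C$, with multiplication given by evaluation.
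Duality gives an isomorphism of algebras $\Ext^*_\C(X,X)\cong\Ext^*_\C(\be,E)$.

The forgetful functor $F:\Z(\C)\to\C$ is an exact functor between finite categories, so it
has a right adjoint $F^r$. A right adjoint of a tensor functor is lax monoidal. Hence
$A=F^r(E)$ is an algebra in $\Z(\C)$, and the counit $F(A)\to E$ is a homomorphism of
algebras. Therefore the composite
\[
\Ext^*_{\Z(\C)}(\be,A)\to\Ext^*_\C(\be,F(A))\to\Ext^*_\C(\be,E)
\]
is a homomorphism of algebras. It is bijective: if $Q$ is a projective resolution of $\be$
in $\Z(\C)$, then $F(Q)$ is a projective resolution of $\be$ in $\C$, and the composite is
induced by the adjunction isomorphism $\Hom(Q,A)\cong\Hom(F(Q),E)$. Now apply
Proposition~\ref{PI braided}.
\end{proof}

\begin{corollary}
\label{PI corollary}
Let $S$ be the direct sum of the simple objects of $\C$. If the algebra $\Ext^*_\C(S,S)$ is
finitely generated, then for all objects $X,Y$ the dimension of $\Ext^n_\C(X,Y)$ is bounded
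by a polynomial in $n$.
\end{corollary}

\begin{proof}
Choose $m$ such that $V=\bigoplus_{i\leq m}\Ext^i_\C(S,S)$ generates the algebra. The space
$V$ contains $1$ and is stable under multiplication by elements of degree zero. Hence
$\Ext^n_\C(S,S)\subseteq V^n$ for $n\geq1$. A finitely generated algebra that satisfies a
polynomial identity has finite Gelfand--Kirillov dimension, by a theorem of Berele based on
Shirshov's height theorem \cite[Ch.~10]{KL}. So by Theorem~\ref{PI theorem}, $\dim V^n$ is
bounded by a polynomial in $n$. Finally,
$\dim\Ext^n_\C(X,Y)\leq\ell(X)\,\ell(Y)\dim\Ext^n_\C(S,S)$.
\end{proof}

\begin{remark}
The hypothesis of Corollary~\ref{PI corollary} holds when $\C$ is equivalent, as an abelian
category, to the category of modules over a Koszul algebra, since $\Ext^*_\C(S,S)$ is then
generated in degrees $0$ and $1$. Thus over any algebraically closed field, all
finite-dimensional modules over a finite-dimensional Hopf algebra that is Koszul as an
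algebra have finite complexity.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
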